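\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\def\Z{\mathbb Z} \def\R{\mathbb R} \def\eps{\varepsilon}
\def\fa{\mathfrak a} \def\fb{\mathfrak b} \def\fp{\mathfrak p} \def\fq{\mathfrak q}
\def\fv{\mathfrak v} \def\fd{\mathfrak d} \def\fM{\mathfrak M}
\def\OO{\mathcal O} \def\cP{\mathcal P} \def\cQ{\mathcal Q} \def\cR{\mathcal R} \def\cZ{\mathcal Z}
\def\x{\mathbf x} \def\y{\mathbf y} \def\e{\mathbf e}
\def\pp{\mathsf p} \def\qq{\mathsf q} \def\SL{\mathrm{SL}_2(\Z)}

\begin{document}

\title[A square plus a product of exactly $k$ primes]{Every large non-square is the sum of a square and a product of exactly $k$ primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

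\begin{abstract}
We show that there is an absolute constant $k_0$ such that, for each $k\ge k_0$, every sufficiently large non-square is the sum of a square and a product of exactly $k$ distinct primes. This breaks the parity barrier in Conjecture H of Hardy and Littlewood, with no averaging over the number represented. The main step is a Type II estimate for the sequence $N-m^2$, proved by exchanging prime factors between two ideals and counting closed walks in a graph of binary quadratic forms. We rely on three earlier results: the Duke--Friedlander--Iwaniec bound for Weyl sums over quadratic roots, subconvexity for $\mathrm{GL}_2$, and the recent zero-free half-plane for Hecke characters of finite order.
\end{abstract}

\maketitle

\section{Introduction}

Two of the conjectures in the memoir \cite{hl} of Hardy and Littlewood ask for a representation with a prime and only one other summand.

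\begin{conjecture}[Conjecture A]\label{cA} Every large even number is the sum of two primes.
\end{conjecture}

\begin{conjecture}[Conjecture H]\label{cH} Every large non-square is the sum of a prime and a square.
\end{conjecture}

With three or more prime summands the circle method is decisive. Tao \cite{tao} used it to represent every odd number greater than $1$ by at most five primes, and Helfgott \cite{helf} reduced five to three. These arguments bound two exponential sums in $L^2$ and a third in $L^\infty$. A binary problem has no third factor, so one usually turns to a sieve and settles for a number with boundedly many prime factors. The parity obstruction then prevents one from saying how many factors there are, or even whether their number is even or odd. To go further one needs bilinear (``Type II'') information.

For shifted primes such information was recently obtained in \cite{oa2,oa3}, where it is shown in particular that $\mu(p-1)=1$ infinitely often. Conjecture \ref{cH} concerns a much thinner sequence, since only about $\sqrt N$ integers up to $N$ have the form $N-m^2$. It holds for almost all $N$, by Davenport and Heilbronn \cite{dh}, with a power saving in the number of exceptions \cite{bpp}. For the fixed polynomial $m^2+1$, Iwaniec \cite{iw} found infinitely many values with at most two prime factors. Grimmelt and Merikoski \cite{gm} have Type I and Type II estimates for divisors of $m^2+h$ that are uniform in $h>0$, but the complementary divisor there carries no arithmetic weight. Grimmelt, Merikoski, Pandey and Pascadi \cite{gmpp} detect primes, and products of exactly $k$ primes, among the values $m^2+h$, for almost all $h$ in a range of polynomial length.

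We prescribe the number of prime factors for every individual $N$.

\begin{theorem}\label{main}
There is an absolute constant $k_0$ with the following property. If $k\ge k_0$ and $N$ is a non-square that is sufficiently large in terms of $k$, then
$$N=m^2+p_1\cdots p_k$$
with distinct primes $p_1,\dots,p_k$ for at least $\sqrt N/\log^6N$ natural numbers $m$.
\end{theorem}

This falls short of Conjecture \ref{cH}, which is the case $k=1$, and it says nothing about Conjecture \ref{cA}. The constant $k_0$ is large and we have not computed it.

Besides textbook material \cite{ik}, the proof uses three results.

\begin{theorem}[Weyl sums for quadratic roots {\cite[Theorem 1.1]{dfi}}]\label{dfi}
Let $d$ be a positive fundamental discriminant and $h,q\ge1$. Let $V$ be smooth and supported on $[y,2y]$, $y\ge1$, with $|V(x)|\le1$ and $x^2|V''(x)|\le1$. Then
$$\sum_{q\mid c}V(c)\sum_{\substack{b\bmod c\\ b^2\equiv d\ (c)}}e(hb/c)\ll h^{1/4}(y+h\sqrt d)^{3/4}d^{1/8-1/1331}.$$
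\end{theorem}

\begin{theorem}[Subconvexity {\cite[Theorem 1.1]{mv}}]\label{subc}
There is $0<\delta_0<1/4$ such that $L(\frac12,\pi)\ll C(\pi)^{1/4-\delta_0}$ for all unitary cuspidal automorphic representations $\pi$ of $\mathrm{GL}_1$ or $\mathrm{GL}_2$ over $\mathbb Q$, where $C(\pi)$ is the analytic conductor.
\end{theorem}

\begin{theorem}[Zero-free half-plane {\cite[Main theorem]{liu}}]\label{qrh}
If $\psi$ is a Hecke character of finite order of a number field, then $L(s,\psi)$ has no zeros with $\Re s>7/8$.
\end{theorem}

Theorem \ref{qrh} is taken from a 2026 preprint of Liu, which extends \cite{oa1} and \cite{ct}. Any fixed half-plane, such as that of \cite{ct}, would serve after adjusting constants.

We now describe the proof. Write $N-m^2=ab$ with $a\asymp H\sqrt N$, where $H$ is a power of $\log N$. After Cauchy--Schwarz in $b$, two values $a,a'$ with the same $b$ satisfy
$$aa'=x^2-t^2N,\qquad x\equiv a\pmod t,\qquad t\ll H.$$
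We detect the congruence by Dirichlet characters, whose conductors play the part of the denominators in the circle method.

On the ``minor arcs'' (large conductors) we exchange a prime factor of $a$ with one of $a'$. This preserves the equation but changes the congruence, and so attaches almost independent random phases to the vertices of a graph. We bound the graph by the trace method, as in Helfgott and Radziwi{\l}{\l} \cite{hr}. Before doing so we raise its degree by multiplying both ends of each edge by many small primes. This padding device is borrowed from \cite{oa2}, and is akin to the Kikuchi matrices of \cite{wem}.

The ``major arcs'' lead to Hecke characters of $\mathbb Q(\sqrt N)$. Most of them are removed by a small prime factor, following Matom\"aki and Radziwi{\l}{\l} \cite{mr}. The others may have infinite order. Theorem \ref{qrh} does not cover these (see \cite{sono} for the state of that problem), and we do not show that they contribute little. Instead we pass to a dense model, in the spirit of \cite{green,mt}, and bound the bilinear form with constant $1+O(\eps)$. Subconvexity leaves room for two extra primes of total size $N^\delta$, and we prove that these damp every non-trivial character by a fixed factor. The parity-sensitive term is then strictly smaller than the main term.

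\section{Notation}

Write $N=f^2N_0$ with $N_0>1$ squarefree, and put $X:=\sqrt N$, $L:=\log N$, $e(x):=e^{2\pi ix}$. Let $K:=\mathbb Q(\sqrt N)$, with quadratic character $\chi_K$ and Galois conjugation $*$, and let $\OO:=\Z[\sqrt N]$. A prime $p$ is \emph{split} if $p\nmid2N$ and $\chi_K(p)=1$.

\subsection*{Parameters}
Fix $\delta\le\delta_0/10$ with $1/\delta$ a positive integer. Let $\eps>0$ be small in terms of $\delta$. Fix integers $U,S\ge300/\delta$ with $e^{-\delta U}\le\eps^2$ and $e^{-S/10}\le\eps$, and let $\kappa:=10^6S$. Further constants $R,k,\ell$ are chosen, in this order, in Section \ref{final}. Implied constants may depend on all of these, except that those in $O(\eps)$, $O(\eps\ell)$ and $O(\eps\sqrt\ell)$ are absolute. All $o(1)$ terms refer to $N\to\infty$, and \emph{negligible} means smaller than every power of $1/L$. Set
\begin{gather*}
D:=L^{100},\quad z:=D^{10},\quad P_1:=z^S,\quad H:=P_1^2,\quad Y:=HX,\\
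P:=e^{(\log L)^2},\quad Q:=e^{\sqrt L},\quad Q':=\frac{P_1P^\kappa Q}{H^2},\quad A:=\frac{Y}{P_1P^\kappa Q}.
\end{gather*}
Thus $AQ'=X/H$. Let $\cP_1,\cP,\cQ,\cQ'$ be the sets of split primes in $(y,2y]$ for $y=P_1,P,Q,Q'$ respectively. These four sets are disjoint, and we call their elements \emph{label primes}.

\subsection*{Ideals and forms}
An \emph{ideal} is an ideal of $\OO$ coprime to $2N$. Such ideals factor uniquely and may be identified with ideals of the maximal order. The norms of $\fa,\fb,\dots$ are written $a,b,\dots$. An ideal is \emph{primitive} if no rational prime divides it. The primitive ideals are the lattices $\Z a+\Z(\nu+\sqrt N)$, where $(a,2N)=1$ and $\nu\bmod a$ solves $\nu^2\equiv N$.

A \emph{form} is a polynomial $F(i,j)=ai^2+2\nu ij+cj^2$ with integers $a,\nu,c$ satisfying $\nu^2-ac=N$. We denote it by $F_{a,\nu}$. Modulo a split prime $p$, a form has exactly two zeros in $\mathbb P^1(\mathbb F_p)$.

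\subsection*{Characters}
For $r\ge1$ let $\Psi_r$ be the dual of the compact group
$$G_r:=\mathbb A_K^\times\big/K^\times\,\R_{>0}\,\{x\in\widehat\OO^\times:x\equiv1\bmod r\widehat\OO\},$$
with $\R_{>0}$ embedded diagonally at infinity. On positive $(x,x')$ at infinity, $\psi\in\Psi_r$ equals $(x/x')^{i\tau}$ for some real $\tau=\tau(\psi)$. It has finite order exactly when $\tau=0$, and the conjugate character $\psi^*(\fa):=\psi(\fa^*)$ has $\tau(\psi^*)=-\tau$. The function $L(s,\psi)$ belongs to a cusp form on $\mathrm{GL}_2$ over $\mathbb Q$ or is a product of two Dirichlet $L$-functions. Its analytic conductor is $O(Nr^2(1+|\tau|+|s|)^2)$.

Call $\psi$ \emph{mild} if $|\tau(\psi)|\le P$ and $\psi\in\Psi_r$ for some $r\le P$ with no prime factor above $z$. Let $\mathcal X$ be the set of those for which moreover $|\tau(\psi)|\le z$ and $r\le z^2$.

Theorem \ref{qrh} and the explicit formula give, for mild $\psi$ of finite order and $x\ge z$,
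\begin{equation}\label{pnt}
\sum_{p\le x\text{ split}}\ \sum_{\fp\mid p}\psi(\fp)\log p=1_{\psi=1}\,x+O(x^{9/10}).
\end{equation}
In particular $L(1,\chi_K)=L^{o(1)}$. A Dirichlet character composed with the norm is trivial only if it is induced by $1$ or $\chi_K$.

For functions on ideals, $\alpha*\beta$ is Dirichlet convolution, and
$$\hat\alpha(\psi,\sigma):=\sum_\fa\frac{\alpha(\fa)\psi(\fa)}{a^{1+i\sigma}},\qquad\|\alpha\|_p^p:=\sum_\fa\frac{|\alpha(\fa)|^p}{a}.$$

\subsection*{Sifted sets and the bilinear form}
Let $\cZ$ be a finite set of split primes. The primitive ideals whose norms have no factor in $\cZ$ have natural density
$$d(\cZ)=d(\emptyset)\prod_{p\in\cZ}\Bigl(1-\frac2{p+1}\Bigr),\qquad d(\emptyset)=L^{o(1)}.$$
Let $\rho_\cZ$ be their indicator function divided by $d(\cZ)$. If $\cZ$ consists of all split primes up to a fixed power of $N$, then $d(\cZ)\asymp1/L$ by \eqref{pnt}. When $\cZ$ consists of the label primes and the split primes up to $z$, we denote the sifted set by $\cR$ and write $\rho:=\rho_\cZ=L^{o(1)}1_\cR$.

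Let $\gamma$ be the indicator of the ideals whose norm is a product of one prime from $\cP_1$, $\kappa$ distinct primes from $\cP$ and one prime from $\cQ$. Let $\gamma'$ be the indicator of the ideals with norm in $\cQ'$. Fix a non-zero smooth $\eta:\R\to[0,1]$ supported on $[-\frac12,\frac12]$. We study the symmetric bilinear form
$$B(\alpha,\beta):=\sum_{(N-m^2,2N)=1}\eta(m/X)\,(\gamma*\gamma'*\alpha*\beta)\bigl((m+\sqrt N)\bigr).$$

\section{Exponential sum estimates}

To reduce to fundamental discriminants we weight the forms. Let $\varpi(F)$ be the number of lattices containing $\Z^2$ with index $f$ on which $F$ has an integral Gram matrix. This is invariant under $\SL$, and depends only on the similarity class of $F$ over $\Z_p$ for $p\mid f$.

By Hermite normal form, $\varpi(F_{a,\nu})$ counts the solutions of
$$a=r^2a_0,\qquad\nu\equiv ra_0s+f\nu_0\pmod a,\qquad \nu_0^2\equiv N_0\pmod{a_0}$$
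with $r\mid f$, $0\le s<r$ and $0\le\nu_0<a_0$. Hence $\varpi(F_{a,\nu})\ge1$ when $(a,f)=1$, and
\begin{equation}\label{hecke}
\sum_{\nu\bmod a}\varpi(F_{a,\nu})e\Bigl(\frac{h\nu}a\Bigr)=\sum_{\substack{r\mid(f,h)\\ a=r^2a_0}}r\sum_{\nu_0^2\equiv N_0\ (a_0)}e\Bigl(\frac{hf}{r^2}\cdot\frac{\nu_0}{a_0}\Bigr).
\end{equation}

\begin{lemma}\label{weyl}
There are an absolute $\delta_1>0$ and a number $0<c_N\ll L$ such that the following holds. Let $Z\ge2$ and $|h|\le Z$, and let $q\le Z$ be a product of split primes. Let $V$ be supported on $[1/Z,Z]$ and bounded by $Z$, together with its first three derivatives. Then
\begin{multline*}
\sum_{q\mid a}V\Bigl(\frac aX\Bigr)\sum_{\nu\bmod a}\varpi(F_{a,\nu})e\Bigl(\frac{h\nu}a\Bigr)\\
=1_{h=0}\,\frac{c_NX}q\prod_{p\mid q}\frac{2p}{p+1}\int V+O(Z^{O(1)}X^{1-\delta_1}).
\end{multline*}
\end{lemma}

\begin{proof}
We may assume that $Z$ is at most a small power of $X$. Apply \eqref{hecke}.

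If $h=0$, the Dirichlet series in $a_0$ is $\zeta(s)L(s,\chi_K)/\zeta(2s)$, with modified factors at the primes dividing $2q$. Move the contour to $\Re s=3/4$ and use Burgess's bound. The residue gives the main term, with $c_N\ll L(1,\chi_K)\sum_{r\mid f}1/r$. The error is $Z^{O(1)}X^{3/4+o(1)}N_0^{3/32}$, which suffices as $N_0\le X^2$.

Let $h\ne0$. By symmetry assume $h>0$. Fix $r\mid(f,h)$ and put $h':=hf/r^2\le Zf$. Apply Theorem \ref{dfi} with $d=N_0$ if $N_0\equiv1\bmod4$. Otherwise apply it with $d=4N_0$, modulus $4a_0$ and frequency $2h'$. This gives the bound $Z^{O(1)}XN_0^{-1/1331}$.

For small $N_0$ we use Hooley's argument \cite{hooley} instead. By reduction theory \cite{zagier}, the pairs $(a_0,\nu_0\bmod a_0)$ correspond bijectively to the representations
$$a_0=b_1i^2+2b_2ij+b_3j^2,\qquad(i,j)=1,\quad i>0,\quad j\ge0,$$
where $b_2^2-b_1b_3=N_0$, $b_1,b_3>0$ and $2b_2>b_1+b_3$. These coefficients are $O(N_0)$. If $j\ge i$ we use
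$$\frac{\nu_0}{a_0}\equiv\frac{\bar i}j-\frac{b_1i+b_2j}{ja_0}\pmod1,\qquad i\bar i\equiv1\pmod j.$$
Since $h'\le Z^{O(1)}a_0$, the last term and $V$ together form a weight of total variation $(ZN_0)^{O(1)}$ in $i$. Split $i$ into classes modulo $q$, complete the sum and apply Weil's bound. The sum over $i$ is then $(ZN_0)^{O(1)}j^{1/2+o(1)}(h',j)^{1/2}$. The range $i>j$ is symmetric, so the total is $(ZN_0)^{O(1)}X^{3/4+o(1)}$. The better of our two bounds saves a power of $X$.
\end{proof}

Given primitive vectors $\x_1,\dots,\x_I\in\Z^2$, the \emph{pattern} of a form $F$ is the set of pairs $(p,i)$ with $p$ a label prime dividing $F(\x_i)$. We compare it with a random model. For each label prime $p$, independently, choose a uniformly random pair of distinct points of $\mathbb P^1(\mathbb F_p)$. Include $(p,i)$ in the random pattern if $\x_i$ reduces to one of the two points.

\begin{lemma}[Random model]\label{model}
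Let $I\le L^{1/10}$. Let $\mathcal D$ be a subset of
$$\{(a,\nu)\in\R^2:|\log(a/X)|\le L^{1/20},\ 0\le\nu<a\}$$
cut out by at most $L$ inequalities of degree at most two, and put $|\mathcal D|:=\int_{\mathcal D}da\,d\nu/a$. Then
$$\sum_\Pi\Bigl|\sum_{\substack{(a,\nu)\in\mathcal D\\ F_{a,\nu}\text{ has pattern }\Pi}}\varpi(F_{a,\nu})-c_N|\mathcal D|\,\mathbf P(\Pi)\Bigr|\ll Xe^{-L^{1/10}}.$$
\end{lemma}

\begin{proof}
Let $q=N^{o(1)}$ be a squarefree product of label primes, and prescribe the two zeros of $F$ modulo each $p\mid q$. We claim that the forms in $\mathcal D$ with these zeros have total weight
\begin{equation}\label{fixed}
c_N|\mathcal D|\prod_{p\mid q}\binom{p+1}2^{-1}+O(X^{1-\delta_2})
\end{equation}
for an absolute $\delta_2>0$.

Choose a matrix in $\SL$ with entries $N^{o(1)}$ whose columns reduce to the prescribed points. By adding a large multiple of $q$ times the second row to the first, we may arrange that every $F$ in $\mathcal D$ takes a positive value $XN^{o(1)}$ on the first column. This change of variables preserves $\varpi$ and the measure $da\,d\nu/a$, and turns the congruences into $q\mid a$, $q\mid c$.

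The forms satisfying these congruences correspond, with the same weight, to the forms $F_{aq,\nu}$ with $q^2\mid aq$. Lemma \ref{weyl} at level $q^2$ counts the latter in boxes in the coordinates $(aq/X,\nu/(aq))$ with a power saving, by smoothing and Fourier expansion. Our region has diameter $N^{o(1)}$ in these coordinates and is bounded by $O(L)$ algebraic curves of bounded degree. Approximating it from inside and outside by boxes of side a small negative power of $X$ proves \eqref{fixed}.

Call $p$ active if it occurs in the pattern. In the model these events are independent, and their probabilities sum to at most $\sum_p2I/p\le I$. Let $M:=\lfloor L^{1/4}\rfloor$. There are only $N^{o(1)}$ ways to select at most $2M$ label primes and prescribe zeros modulo them, so we may use \eqref{fixed} for all these events at once.

For a pattern with fewer than $M$ active primes, expand the condition that no other prime is active by inclusion--exclusion, truncated at $M$ primes. By Bonferroni's inequalities, the truncation errors have total model probability at most $e^II^M/M!$ when summed over all these patterns. The remaining patterns have probability at most $I^M/M!$ by the union bound. Both bounds are at most $e^{-M}$, and both transfer to the weighted count by \eqref{fixed}.
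\end{proof}

\section{Basic bounds on character sums}

Normalise Haar measure on $G_r$ by the local coordinate $\log(x/x')$, and let $v_r$ be the total volume. By the class number formula, $v_r=|(\OO/r\OO)^\times|\,XL^{o(1)}$. Let $w$ be smooth and compactly supported, let $c\in(\OO/r\OO)^\times$, and let $\mathfrak n$ be a fractional ideal coprime to $2Nr$. Fourier inversion on $G_r$ gives
\begin{equation}\label{poisson}
\sum_\theta w\Bigl(\log\frac\theta{\theta^*}\Bigr)=\frac1{v_r}\sum_{\psi\in\Psi_r}\omega_c(\psi)\,\hat w(\tau(\psi))\,\psi(\mathfrak n),
\end{equation}
for the appropriate sign convention in $\hat w$, where $|\omega_c|=1$ and $\omega_1=1$. Here $\theta$ runs over the totally positive generators of $\mathfrak n$ that lie in $\OO_p^\times$ and are congruent to $c$ modulo $r\OO_p$ for all $p\mid2Nr$. For integral $\mathfrak n$ this says that $\theta\in\OO$ and $\theta\equiv c\bmod r\OO$.

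\begin{lemma}[Global $L^2$ estimate]\label{mvt}
Let $\alpha$ be supported on primitive ideals coprime to $r$ with norms in $[y,My]$, where $y\ge X$ and $M\ge1$. Then for all real $\tau_0,\sigma$,
$$\sum_{\psi\in\Psi_r:\,|\tau(\psi)-\tau_0|\le1}|\hat\alpha(\psi,\sigma)|^2\ll Mr^2L\|\alpha\|_2^2.$$
\end{lemma}

\begin{proof}
Majorise the range of $\tau$ by some $\hat w\ge0$, with $w\ll1$ supported on $[-1,1]$. Expand the square and apply \eqref{poisson} to $\fa/\fa'$ with $c=1$. By the arithmetic-geometric mean inequality the sum is $\ll v_r\sum_\fa|\alpha(\fa)|^2a^{-2}n(\fa)$. Here $n(\fa)$ counts the elements $x+t\sqrt N\in\fa$ with both conjugates $O(a\sqrt M)$; they arise as generators of $\fa\fa'^*$. There are $O(a\sqrt M/X)$ choices for $t$, and then $x\equiv t\nu\bmod a$ leaves $O(\sqrt M)$ choices for $x$.
\end{proof}

Let $\gamma_1$ be the indicator of the prime ideals above $\cP_1$. Let $T$ consist of the trivial character and all $\psi\in\mathcal X$ such that $|\hat\gamma_1(\psi,\sigma)|\ge P_1^{-\delta/10}$ for some $|\sigma|\le z$.

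\begin{lemma}\label{few}
We have $|T|\le N^{\delta/5}$.
\end{lemma}

\begin{proof}
Split $\gamma_1$ into two parts, each containing one ideal above each prime, so that the convolution powers of either part are supported on primitive ideals. Apply Lemma \ref{mvt} to the $j$-th powers, with $j:=\lceil\log X/\log P_1\rceil$, at values of $\sigma$ spaced $1/P_1$ apart. This gives
$$|T|\le L^{O(1)}2^jj!\,(4P_1^{\delta/10})^{2j}\le N^{\delta/10+\delta/20+o(1)},$$
since $j!\le L^j$ and $P_1\ge L^{10/\delta}$.
\end{proof}

A \emph{test function} is a function supported on an interval of length $O(1)$ inside $[(\frac12-2\delta)L,5L]$ and bounded by $P$, together with its first three derivatives.

\begin{lemma}[Local $L^2$ estimate]\label{bessel}
Let $\cZ$ be a set of split primes up to $N^{1/u}$, $u\ge100/\delta$, containing all those up to $z$. Let $T'$ be a set of at most $N^{\delta/4}$ mild characters, and let $V\ge0$ be a test function.
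\begin{itemize}
\item[(i)] If $|\alpha|\le\rho_\cZ$ and $|\sigma_\psi|\le P$, then
$$\sum_{\psi\in T'}\Bigl|\sum_\fa\frac{\alpha(\fa)\psi(\fa)V(\log a)}{a^{1+i\sigma_\psi}}\Bigr|^2\le(1+O(e^{-\delta u}))\Bigl(\int V\Bigr)^2+O(N^{-\delta}).$$
\item[(ii)] If $V_1$ is a test function with $|V_1|\le V$, then
$$\sum_{\psi\in T'}\Bigl|\sum_\fa\frac{\rho_\cZ(\fa)\psi(\fa)V_1(\log a)}a-1_{\psi=1}\int V_1\Bigr|^2\le O(e^{-\delta u})\Bigl(\int V\Bigr)^2+O(N^{-\delta}).$$
\end{itemize}
The constants in $O(e^{-\delta u})$ are absolute.
\end{lemma}

For $\rho_\cZ=\rho$ we may take $u=\sqrt L/2$, so the right side of (ii) is then negligible.

\begin{proof}
Let $d\le N^\delta$ be a squarefree product of split primes, and let $\psi$ be a quotient of two mild characters, possibly imprimitive. The series $\sum_{d\mid a}\psi(\fa)a^{-s}$ over primitive ideals is $L(s,\psi)$ times a function that is holomorphic and of size $N^{o(1)}$ for $\Re s\ge3/4$. Theorem \ref{subc} and the Phragm\'en--Lindel\"of principle give $L(s,\psi)\ll|s|^{1/2}N^{1/8-\delta_0/2+o(1)}$ on $\Re s=3/4$. Moving the contour there, we obtain
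\begin{equation}\label{typeI}
\sum_{\substack{\fa\text{ primitive}\\ d\mid a}}\frac{\psi(\fa)V_1(\log a)}a=1_{\psi=1}\,d(\emptyset)\prod_{p\mid d}\frac2{p+1}\int V_1+O(N^{-3\delta}).
\end{equation}
Here the trivial character is taken to be identically $1$. The same holds if $V_1(y)$ is multiplied by $e^{i\sigma y}$ with $|\sigma|\le2P$.

The fundamental lemma of the sieve \cite[Lemma 6.3]{ik}, in dimension two and at level $N^\delta$, now gives functions $\rho^-\le\rho_\cZ\le\rho^+$ on primitive ideals such that
$$\sum_\fa\frac{\rho^\pm(\fa)\psi(\fa)V_1(\log a)}a=1_{\psi=1}(1+O(e^{-\delta u}))\int V_1+O(N^{-2\delta+o(1)}).$$
Suppose $|\alpha|\le\rho^+$. By duality and Cauchy--Schwarz with the weight $\rho^+$, the left side of (i) is at most
$$\Bigl(\sum_\fa\frac{|\alpha(\fa)|V(\log a)}a\Bigr)\Bigl((1+O(e^{-\delta u}))\int V+O(N^{-3\delta/2})\Bigr).$$
This proves (i). Statement (ii) is immediate with $\rho^+$ in place of $\rho_\cZ$. For the difference, apply the last bound with $\alpha=(\rho^+-\rho_\cZ)V_1/V$ and use $|\alpha|\le\rho^+-\rho^-$.
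\end{proof}

\section{Minor arcs}

A \emph{triple} $(\fa,\fa',\theta)$ consists of two primitive ideals and a totally positive generator $\theta=x+t\sqrt N\in\OO$ of $\fa\fa'^*$ with $t\ne0$. Since $\theta\in\fa$, we can write $\theta=ua+t(\nu+\sqrt N)$. The class $u\bmod t$ is characterised by
\begin{equation}\label{udef}
\theta\equiv ua\pmod{t\fa},
\end{equation}
and it is coprime to $t$ because $\fa'$ is primitive. Put
$$\Xi_t(u):=\frac1{\phi(|t|)}\sum_{\substack{d\mid t\\ d>D^4}}\ \sum_{\chi\text{ primitive}\bmod d}\chi(u).$$
This is real, and $\Xi_t(u^{-1})=\Xi_t(u)$.

\begin{proposition}[Large conductors]\label{minor}
Let $\alpha$ be supported on ideals in $\cR$ of norm $\asymp A$, with $\|\alpha\|_2\le L^{10}$ and $|\alpha|\le P$, and let $g:=\gamma*\alpha$. Let $|c(t)|\le1$ be supported on $H/D\le|t|\ll H$. Then, uniformly in real $\sigma,\sigma'$,
$$\Sigma:=\sum_{(\fa,\fa',\theta)}c(t)\,a^{i\sigma}a'^{\,i\sigma'}g(\fa)\overline{g(\fa')}\,\Xi_t(u)\ll\frac{YL^{21}}{D^3}.$$
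\end{proposition}

The proof occupies the rest of this section. If exactly one prime of $\cQ$ divides $v$, we call it $\qq(v)$. We write $\pp(v)$ for the product of the primes of $\cP$ dividing $v$.

\subsection{Exchanging two primes}
Write $\fa=\fq\fa_1$ and $\fa'=\fq'\fa_1'$ with $\fq,\fq'$ above $\cQ$. The map
$$(\fq\fa_1,\ \fq'\fa_1',\ \theta)\longmapsto(\fq'^*\fa_1,\ \fq^*\fa_1',\ \theta)$$
is an involution on the triples in $\Sigma$, and it preserves $g(\fa)$ and $g(\fa')$. It leaves $\fa$ unchanged at the primes dividing $t$ and multiplies $a$ by $q'/q$. So by \eqref{udef} it multiplies $u$ by $q/q'$. Hence
\begin{equation}\label{swapped}
\Sigma=\sum_{(\fa,\fa',\theta)}c(t)\,a^{i\sigma}a'^{\,i\sigma'}\Bigl(\frac{\qq(a)}{\qq(a')}\Bigr)^{i(\sigma'-\sigma)}g(\fa)\overline{g(\fa')}\ \Xi_t\Bigl(u\frac{\qq(a)}{\qq(a')}\Bigr).
\end{equation}

\subsection{Padding}
Let $J:=\lfloor L^{1/100}\rfloor$ and $n:=2\lceil J\log P\rceil$. Then $J^\kappa\ge H^3$ and $n\le L^{1/50}$. Fix a large constant $C$. Call $v\ge1$ \emph{admissible} if exactly $J$ primes of $\cP$ and exactly one prime of $\cQ$ divide it, and
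$$C^{-1}YP^{-\kappa}\le v/\pp(v)\le CYP^{-\kappa}.$$

We define a graph. A vertex is an $\SL$-class of pairs $(F,\x)$ with $\x\in\Z^2$ primitive and $F(\x)$ admissible. Moving $\x$ to $\e:=(1,0)$ identifies it with a pair $(v,\nu\bmod v)$, and hence with a primitive ideal $\fv$ when $(v,2N)=1$.

An edge from $(F,\x)$ to $(F,\y)$ is a class of $(F,\x,\y)$ such that $\x,\y$ lie in the same component of $\{F>0\}$ and
$$\det(\x,\y)=t\Delta,\qquad H/D\le|t|\le CH,$$
where $\Delta$ is a product of $J-\kappa$ distinct primes of $\cP$ dividing both $v=F(\x)$ and $v'=F(\y)$. The determinant determines $t$ and $\Delta$. Define $u$ by $\y\equiv u\x\bmod t$.

When $(vv',2N)=1$, take $\x=\e$ and $\y=(i,j)$. In the classical correspondence between forms and ideals, $\xi:=iv+j(\nu+\sqrt N)$ is a totally positive generator of $\fv\fv'^*$, and each such generator in $\OO$ comes from exactly one vector $\y$.

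We need two facts about edges. Both follow from $v\asymp v'\asymp\Delta Y$ and
$$(iv+j\nu)^2=vv'+t^2\Delta^2N\ll v^2.$$
\begin{itemize}
\item[(E1)] Given $F,\x,t,\Delta$, there are $O(1)$ choices for $\y$.
\item[(E2)] Each edge has $|\log(\xi/\xi^*)|\ll1$, and these logarithms add along a walk. So if $0\le\nu<v$, every vector reached from $\e$ in at most $2n$ steps has size $e^{O(n)}$.
\end{itemize}

Take a triple in \eqref{swapped} and an ideal $\fd$ whose norm $\Delta$ is a product of $J-\kappa$ distinct primes of $\cP$ not dividing $aa'$. Then $\Delta\theta$ gives an edge from $\fd\fa$ to $\fd\fa'$ with the same $t$ and $u$. Conversely, take an edge between ideals $\fv,\fv'$ whose norms are squarefree at $\cP$. Each $p\mid\Delta$ divides both $j$ and $\xi\xi^*$, so it divides $\xi$. Thus $\fv$ and $\fv'$ are divisible by the same prime above $p$, and we recover $\fd$ and the triple uniquely.

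The number of choices of $\fd$ depends only on the number of primes of $\cP$ dividing $aa'$, and is at least
$$\Lambda:=2^{J-\kappa}\binom{|\cP|-2\kappa}{J-\kappa}.$$
Averaging over $\fd$, we obtain
$$\Sigma=\Lambda^{-1}\sum_{\fv,\fv'}\varphi(\fv)M(\fv,\fv')\varphi'(\fv'),$$
where $M$ is the adjacency matrix for edge weights of the shape
\begin{equation}\label{weight}
c\bigl(t,\Delta,\pp(v),\pp(v')\bigr)\,\Xi_t\bigl(u\,\qq(v)/\qq(v')\bigr),\qquad|c|\le1.
\end{equation}
The functions $\varphi,\varphi'$ are supported on the products of some $\mathfrak h\in\cR$ with a prime above $\cP_1$, a prime above $\cQ$, and $J$ primes above distinct elements of $\cP$. There they have modulus $|\alpha(\mathfrak h)|$. Since $J^2=o(|\cP|)$, their unweighted $\ell^2$ norms satisfy
\begin{equation}\label{norms}
\|\varphi\|^2=\|\varphi'\|^2\ll2^J\binom{|\cP|}J\frac{YL^{20}}{P^\kappa}\ll\Theta:=\frac{\Lambda YL^{20}}{J^\kappa}.
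\end{equation}
The adjoint of $M$ also has weights of the shape \eqref{weight}. By taking Hermitian and skew-Hermitian parts we may assume that $M$ is Hermitian.

For $F=F_{v,\nu}$ with $v$ admissible and $0\le\nu<v$, let $M_F$ be the matrix with the same weights whose rows and columns are the vectors $\x$ themselves. Walks from the vertex $(F,\e)$ lift uniquely to walks for $M_F$ from $\e$. Put $E:=J^\kappa L/D^3$. We shall show that
\begin{equation}\label{trace}
\sum_F\varpi(F)\,M_F^{2n}(\e,\e)\le Xe^{O(n)}E^{2n}.
\end{equation}

Let us see why this suffices. We have $M_F^{2n}(\e,\e)=\sum_\y|M_F^n(\e,\y)|^2\ge0$. The support of $\varphi'$ has at most $Xe^{O(n)}$ elements, and $\varpi\ge1$ on it. So (E2) and Cauchy--Schwarz give
$$\langle M^n\varphi',\varphi'\rangle\le P^2\sum_{F\in\operatorname{supp}\varphi'}\sum_\y|M_F^n(\e,\y)|\le Xe^{O(n)}E^n.$$
By Jensen's inequality, $\|M\varphi'\|^n\le\|\varphi'\|^{n-2}\langle M^n\varphi',\varphi'\rangle$. Since $\Theta\ge X$, it follows from \eqref{norms} that $\|M\varphi'\|\ll\Theta^{1/2}E$. Hence $\Sigma\ll\Theta E/\Lambda=YL^{21}/D^3$, as required.

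\subsection{Closed walks}
Expand the left side of \eqref{trace} over walks $\e=\x_0,\x_1,\dots,\x_{2n}=\e$ and over the characters $\chi_1,\dots,\chi_{2n}$ in the factors $\Xi_{t_i}$. The primes of $\cQ$ enter the weight only through
$$\prod_{i=1}^{2n}\chi_i\bigl(\qq(F(\x_{i-1}))\bigr)\,\overline{\chi_i}\bigl(\qq(F(\x_i))\bigr).$$
Call a term \emph{unbalanced} if some $\x_i$ occurs only once in $\x_0,\dots,\x_{2n}$ and $\chi_{i+1}\overline{\chi_i}$ is not induced by $1$ or $\chi_K$.

\emph{Unbalanced terms.} Fix the vectors, the characters and the numbers $\pp(F(\x_i))$. By (E2) there are $e^{O(n^2)}$ choices. The conditions on sizes and components restrict $F$ to a region $\mathcal D$ as in Lemma \ref{model}, and the rest of the summand is a bounded function of the pattern. We may therefore pass to the random model, in which the primes of $\cP$ and $\cQ$ behave independently.

Suppose that the walk has $I$ distinct vectors. If $\mathcal D$ is non-empty they are pairwise non-proportional. Their determinants are $e^{O(n)}<Q$, so they remain distinct in $\mathbb P^1(\mathbb F_q)$ for each $q\in\cQ$. Two of them share a prime of $\cQ$ with probability $O(n^2/Q)$.

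Outside this event, condition on each vector having exactly one prime of $\cQ$, and on the primes of all vectors other than $\x_i$. The prime of $\x_i$ then takes each unused value $q$ with probability proportional to $1/(q-I)$. By \eqref{pnt}, $\chi_{i+1}\overline{\chi_i}(q)$ has mean $O(Q^{-1/20})$. So the unbalanced terms contribute in total
$$\ll Xe^{O(n^2)-L^{1/10}}\ll X.$$

\emph{Other terms.} We bound these in absolute value, for each $F$. Call the step from $\x_i$ to $\x_{i+1}$ a \emph{return} if $\x_{i+1}\in\{\x_0,\dots,\x_i\}$. Otherwise call it \emph{forced} if $\x_i$ occurs only once in the walk, and \emph{free} if not. Fix the types of the steps, in at most $3^{2n}$ ways, and sum over one step at a time.
\begin{itemize}
\item A return has at most $2n$ possible endpoints. The characters then have total weight at most $1$.
\item A free step has total weight $O(J^\kappa H)$ by (E1), as there are at most $J^\kappa$ choices for $\Delta$.
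\item In a forced step there are at most two choices for $\chi_{i+1}$. Its conductor exceeds $D^4$ and divides $t$, which leaves $O(H/D^4)$ values of $t$. Since $1/\phi(|t|)\ll LD/H$, the total weight is $O(E)$.
\end{itemize}
If there are $j$ returns, at most $2j$ positions in the walk carry a repeated vector, so at most $2j$ steps are free. The total weight is therefore at most
$$e^{O(n)}E^{2n}\Bigl(\frac{2nD^3}{J^\kappa}\Bigr)^j(HD^3)^{2j}\le e^{O(n)}E^{2n},$$
because $J^\kappa\ge H^3$. Finally $\sum_F\varpi(F)\le Xe^{O(n)}$ by Lemma \ref{weyl}. This proves \eqref{trace}, and with it Proposition \ref{minor}.

\section{The Type II estimate}

\begin{theorem}\label{typeII}
Let $\alpha,\beta$ be supported on ideals in $\cR$ of norm $\asymp A$, with $\|\alpha\|_2,\|\beta\|_2\le L^{10}$ and $|\alpha|\le P$. Then
$$|B(\alpha,\beta)|^2\ll X^2\bigl(L^{-50}+z^8\mathcal E(\alpha)\bigr),\qquad\mathcal E(\alpha):=\sum_{\psi\in T}\int_{-z}^z|\hat\alpha(\psi,\sigma)|^2\,d\sigma.$$
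\end{theorem}

\begin{proof}
The function $g:=\gamma*\alpha$ is supported on primitive ideals of norm $\asymp Y$, and $\|g\|_2\le L^{10}$. Write $g(a,m)$ for its value on $\Z a+\Z(m+\sqrt N)$, taken to be zero if $(a,2N)>1$. The function $\gamma'*\beta$ is supported on norms $\asymp X/H$. By Cauchy--Schwarz, $|B(\alpha,\beta)|^2\ll L^{20}(X/H)\mathcal V$, where
$$\mathcal V:=\sum_{b\ge1}\ \sum_{\nu^2\equiv N\ (b)}\Bigl|\sum_{m\equiv\nu\ (b)}\eta\Bigl(\frac mX\Bigr)g\Bigl(\frac{N-m^2}b,m\Bigr)\Bigr|^2.$$
It is enough to show that
\begin{equation}\label{var}
\mathcal V\ll Y\bigl(L^{22}/D+z^7\mathcal E(\alpha)\bigr).
\end{equation}

Expand the square, with variables $m$ and $m'=m-tb$. Each value of $t$ contributes at most
$$\sum_{|m|\le X}\ \sum_{\fa\ni m+\sqrt N}|g(\fa)|^2\ll XL^{21}.$$
Indeed, write $\fa=\fq\fa_1$ with $\fq$ above $\cQ$. Then $a_1\le X$, so $\fa_1$ allows $O(X/a_1)$ values of $m$, and each $m$ allows at most $L$ values of $\fq$. We may therefore insert a smooth cutoff that vanishes for $|t|\le H/D$ and equals $1$ for $|t|\ge2H/D$.

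Let $N-m^2=ab$ and $N-m'^2=a'b$, and let $\fa,\fa'$ be the corresponding ideals. The element
$$\theta:=\frac{(\sqrt N+m)(\sqrt N-m')}b=a+t(m+\sqrt N)$$
makes $(\fa,\fa',\theta)$ a triple with $u\equiv1$. Conversely, a triple with $u\equiv1$ determines the integers $m=(x-a)/t$, $m'=(a'-x)/t$ and $b=(N-m^2)/a$. So the remaining part of $\mathcal V$ is
$$\sum_{(\fa,\fa',\theta)}g(\fa)\overline{g(\fa')}\,W\,1_{u\equiv1\ (t)}.$$
Here $W$ is $\eta(\frac{x-a}{tX})\eta(\frac{a'-x}{tX})$, multiplied by the cutoff in $t$ and by smooth cutoffs to $a,a'\asymp Y$.

The identity $m-m'=t(N-m^2)/a$ holds for these real numbers $m,m'$ whatever $u$ is, so $W$ vanishes unless $t\ll H$. Regard $W$ as a function of $\log(a/Y)$, $\log(a'/Y)$ and $\log(\theta/\theta^*)$. It has bounded support, and its derivatives of order $j$ are $O_j(D^j)$.

Expand $1_{u\equiv1}$ in primitive characters $\chi$ of conductor $d\mid t$. The conductors $d>D^4$ give $\Xi_t(u)$. Fourier inversion in $\log a$ and $\log a'$ removes $W$ at a cost $O(D^2)$, so these terms contribute $O(YL^{21}/D)$ by Proposition \ref{minor}.

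At most $D^8$ characters remain. Write $|t|/\phi(|t|)=\sum_{l\mid t}\mu^2(l)/\phi(l)$. Given $t$ and either ideal, there are $O(1)$ triples in the sum. So the terms with $l>z$ contribute $O(D^9YL^{20}/z)$, which is acceptable.

Fix $\chi$ and $l\le z$, and put $r:=dl\le z^2$. Since $(aa',r)=1$, we have $\chi(u)=\chi(x)\overline\chi(a)$. The factor $\chi(x)1_{d\mid t}1_{l\mid t}$ depends only on $\theta\bmod r\OO$. Split $\theta$ into classes, apply \eqref{poisson} to the weight $W/|t|$, and use Fourier inversion in $\log a$ and $\log a'$. The sums over $\fa$ and $\fa'$ then become transforms of $g$, at the twist of $\psi$ by $\overline\chi(a)$ and at $\overline{\psi^*}$. Both operations permute $\Psi_r$ and preserve $|\tau|$. After the arithmetic-geometric mean inequality and summation over $\chi$ and $l$, the total is
$$\ll z^7Y\max_r\sum_{\psi\in\Psi_r}\int_\R|\hat g(\psi,\sigma)|^2\Bigl(1+\frac{|\tau(\psi)|+|\sigma|}D\Bigr)^{-100}d\sigma.$$

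By Lemma \ref{mvt}, the range $|\tau|+|\sigma|>z$ contributes $O(z^{-10})$ to the last sum. In the remaining range $\psi\in\mathcal X$. Write $g=\gamma_1*g_1$, where $g_1$ is supported on primitive ideals of norm $\asymp P_1X$. By Lemma \ref{mvt} for $g_1$, the characters outside $T$ contribute $O(P_1^{-\delta/5}z^7)=O(z^{-10})$. On $T$ we use $|\hat g|\le|\hat\alpha|$. This proves \eqref{var}.
\end{proof}

\section{Major arc estimate}

We first evaluate $B$ when one argument is $\rho$.

\begin{lemma}\label{regular}
There is a number $\fM=XL^{-1+o(1)}$ such that
$$B(\rho,\alpha)=\bigl((1+O(\eps))\|\alpha\|_1+o(1)\bigr)\fM$$
whenever $0\le\alpha\le P_1^{1/10}$ is supported on ideals in $\cR$ of norm $\asymp A$.
\end{lemma}

\begin{proof}
Let $\fb=\Z b+\Z(\nu+\sqrt N)$, with $0\le\nu<b$, lie in the support of $\gamma'*\alpha$. Put $m_j:=\nu+jb$ and $a_j:=(N-m_j^2)/b=-F_{b,\nu}(j,1)$. Only $j\ll H$ matter. Let $\Pi_j$ indicate that the label primes dividing $a_j$ are exactly one from $\cP_1$, $\kappa$ from $\cP$ and one from $\cQ$. The coefficient of $(\gamma'*\alpha)(\fb)$ in $B(1_\cR,\alpha)$ is
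\begin{equation}\label{row}
\sum_j\eta(m_j/X)\,\Pi_j\,1_{(a_j,N)=1}\prod_{p\le z}1_{p\nmid a_j},
\end{equation}
except that $a_j$ must not be divisible by the square of a label prime.

That last condition affects $O(X/P_1)$ values of $m$. By Landreau's inequality \cite{landreau}, the number of divisors of $N-m^2$ coprime to $2N$ has mean square at most an absolute power of $L$. By Cauchy--Schwarz we may drop the condition at a total cost $O(XP_1^{-1/5})$. The primes $p>z$ dividing $N$ remove only $O(LH/z)$ terms from \eqref{row}.

In the random model all $\Pi_j$ have the same mean $\mathbf p=L^{-1/2+o(1)}$. If $j\ne j'$, only $O(1)$ label primes divide $j-j'$, and at any other $p$ the two divisibility events are independent up to $O(p^{-2})$. Hence $\Pi_j$ and $\Pi_{j'}$ have covariance $O(1/P_1)$. So for any fixed set $\mathcal J$ of at most $P_1$ indices, Lemma \ref{model} and Cauchy--Schwarz give
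$$\sum_\fb\Bigl|\sum_{j\in\mathcal J}(\Pi_j-\mathbf p)\Bigr|\ll\frac XHLP_1^{1/2}.$$

Split the range of $j$ into $O(P_1)$ blocks of length $P_1$, on each of which $\eta(m_j/X)$ varies by $O(1/P_1)$. Split each block into residue classes to all moduli up to $P_1^{1/10}$. The errors made in replacing $\Pi_j$ by $\mathbf p$ in all these sums, weighted by $\gamma'*\alpha$, total $O(XLP_1^{-1/5})$.

Since $b$ has no prime factor up to $z$, the condition $p\mid a_j$ for $p\le z$ selects $\varrho(p)$ classes of $j$, where $\varrho(p)\le\min(2,p-1)$ is the number of square roots of $N$ modulo $p$. Apply the fundamental lemma at level $P_1^{1/10}=z^{S/10}$. Up to the errors above, \eqref{row} equals
$$(1+O(\eps))\,\mathbf p\,\frac Xb\int\eta\ \prod_{p\le z}\Bigl(1-\frac{\varrho(p)}p\Bigr).$$
Now sum over $\fb$, using $\|\gamma'\|_1=L^{-1/2+o(1)}$ and $\rho=L^{o(1)}1_\cR$.
\end{proof}

Fix a smooth $\Phi\ge0$ of integral $1$ supported on $[-1,1]$. For $T'\subset T$ define
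\begin{align*}
\alpha_\psi(y)&:=\sum_\fa\frac{\alpha(\fa)\psi(\fa)}aH\Phi\bigl(H(y-\log a)\bigr),\\
\|\alpha\|_{T'}^2&:=\sum_{\psi\in T'}\int|\alpha_\psi(y)|^2dy=\frac1{2\pi}\sum_{\psi\in T'}\int|\hat\alpha(\psi,\sigma)\hat\Phi(\sigma/H)|^2d\sigma.
\end{align*}
Call $\alpha$ \emph{tame} if it is supported on ideals in $\cR$ of norm $\asymp A$, satisfies $|\alpha|\ll L^5$ and $\|\alpha\|_T\ll1$, and there is $T_0\subset T$ with
$$|T_0|\ll z^{11/\delta},\qquad\|\alpha\|_{T\setminus T_0}\ll z^{-5}.$$
Sums and differences of tame functions are tame.

\begin{proposition}\label{sharp}
If $\alpha$ and $\beta$ are tame, then
$$|B(\alpha,\beta)|\le\bigl((1+O(\eps))\|\alpha\|_T\|\beta\|_T+o(1)\bigr)\fM.$$
\end{proposition}

\begin{proof}
Define the dense model
$$\alpha^\sharp(\fa):=\rho(\fa)\sum_{\psi\in T_0}\overline{\psi(\fa)}\,\alpha_\psi(\log a).$$
By Lemma \ref{bessel}(i), the $j$-th derivative of $\alpha_\psi$ is $O_j(L^6H^j)$. In particular $|\alpha^\sharp|^2/\rho\le z^{23/\delta}\le P_1^{1/10}$ on $\cR$. Lemma \ref{bessel}(ii), applied to the test functions $\alpha_\psi\overline{\alpha_{\psi'}}$, gives
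\begin{equation}\label{dense}
\bigl\||\alpha^\sharp|^2/\rho\bigr\|_1=\|\alpha\|_{T_0}^2+o(1).
\end{equation}

Next apply Lemma \ref{bessel}(ii) to $\alpha_\psi(y)e^{-i\sigma y}$ and the set $\overline\psi T$, for each $\psi\in T_0$. It shows that
$$\sum_{\psi'\in T}\bigl|\widehat{\alpha^\sharp}(\psi',\sigma)-1_{\psi'\in T_0}\,\hat\alpha(\psi',\sigma)\hat\Phi(\sigma/H)\bigr|^2$$
is negligible for $|\sigma|\le z$. In that range $\hat\Phi(\sigma/H)=1+O(z/H)$, so $\mathcal E(\alpha-\alpha^\sharp)\ll z^{-10}$. Also $\|\alpha^\sharp\|_2\le L$ by \eqref{dense}.

Construct $\beta^\sharp$ in the same way. Two applications of Theorem \ref{typeII}, and the symmetry of $B$, give $B(\alpha,\beta)=B(\alpha^\sharp,\beta^\sharp)+o(\fM)$. The kernel of $B$ is non-negative, so
$$|B(\alpha^\sharp,\beta^\sharp)|^2\le B\bigl(|\alpha^\sharp|^2/\rho,\rho\bigr)\,B\bigl(\rho,|\beta^\sharp|^2/\rho\bigr).$$
Lemma \ref{regular} and \eqref{dense} complete the proof.
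\end{proof}

\section{Sums of a square and a product of $k$ primes}\label{final}

For $y\ge P$ let $\mu_y$ be the function on the prime ideals above the split primes $p\in(y,2y]$ that is proportional to $\log p$ and has $\|\mu_y\|_1=1$. If $\psi$ is mild of finite order and $|\sigma|\le2H^2$, then \eqref{pnt} gives
\begin{equation}\label{mu}
y^{i\sigma}\hat\mu_y(\psi,\sigma)=1_{\psi=1}\,\mathsf m(\sigma)+o(1),\qquad\mathsf m(\sigma):=\int_0^12^{-i\sigma x}\,dx.
\end{equation}
Let $\mathbf E_y$ denote the average over $y\in[N^{\delta/3},N^{2\delta/3}]$ with respect to $dy/y$, and put
$$\Gamma:=\mathbf E_y\,\mu_y*\mu_{N^\delta/y}.$$
This function is supported on products of two primes, with norm $\asymp N^\delta$. It satisfies $\|\Gamma\|_1=1$ and $\Gamma\ll L$.

In the convolutions below, a prime of norm at least $N^{\delta/3}$ may meet its conjugate. The resulting non-primitive ideals have $\|\cdot\|_1$-mass $O(N^{-\delta/4})$. By Lemma \ref{few} they are negligible in every mean square over characters that we take, and we discard or restore them freely.

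\begin{lemma}[Spectral gap]\label{gap}
There is $c_0\in(0,\frac12)$, depending only on $\delta$, such that
$$|\hat\Gamma(\psi,\sigma)|\le1-c_0\qquad(\psi\in T\setminus\{1\},\ |\sigma|\le H^2).$$
Moreover $\sup_{|\sigma|\le H^2}|\hat\Gamma(\psi,\sigma)|\le z^{-5}$ for all but $O(z^{11/\delta})$ characters $\psi\in T$.
\end{lemma}

\begin{proof}
Let $\cZ$ be the set of split primes up to $N^{\delta/100}$, so that $\rho_\cZ\asymp L$ on its support. Apply Lemma \ref{bessel}(i) to the $(1/\delta)$-th convolution power of $\Gamma$. This gives $\sum_{\psi\in T}|\hat\Gamma(\psi,\sigma_\psi)|^{2/\delta}\ll L^{2/\delta}$ for any $|\sigma_\psi|\le H^2$, and the second claim follows.

Let $\bar\mu:=\mathbf E_y\mu_y$. Its $(3/\delta)$-th convolution power is $O(\rho_\cZ/L)$, and is supported on $N\le a\le N^3$. Split the range of $\log a$ smoothly into $O(L)$ pieces of bounded length. Lemma \ref{bessel}(i) and the triangle inequality give
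\begin{equation}\label{bounded}
\sum_{\psi'\in T'}|\hat{\bar\mu}(\psi',0)|^{6/\delta}\le C_\delta
\end{equation}
for every set $T'$ of at most $N^{\delta/5}$ mild characters, with $C_\delta$ depending only on $\delta$.

Suppose that $|\hat\Gamma(\psi,\sigma)|>1-c_0$ with $\psi\ne1$. By \eqref{mu}, $\tau(\psi)\ne0$. So $\psi':=\psi/\psi^*$ has $\tau(\psi')=2\tau(\psi)\ne0$, and its powers are distinct. Pairing each $\fp$ with $\fp^*$ gives
$$1-c_0<\mathbf E_y|\hat\mu_y(\psi,\sigma)|\le\sum_\fp\frac{\bar\mu(\fp)}p\,\frac{|1+\psi'(\fp)|}2\le1-\frac18\sum_\fp\frac{\bar\mu(\fp)}p|1-\psi'(\fp)|^2.$$
Hence $|\hat{\bar\mu}(\psi'^j,0)|\ge1-j\sqrt{8c_0}\ge\frac12$ for $1\le j\le(32c_0)^{-1/2}$. This contradicts \eqref{bounded} if $c_0$ is small enough.
\end{proof}

We adjust the number of prime factors with small primes. For integers $R'\ge R>2U$ and $0\le i\le2U$, let $\pi_i$ be the restriction to primitive ideals of
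$$\mu_{P^2}^{*(R'+2i)}*\mu_{P^4}^{*(R-i)}.$$
The restriction removes mass $o(1)$. The function $\pi_i$ is supported on products of $R+R'+i$ primes, with norm $\asymp P^{2R'+4R}$, and $\pi_i\le L^{o(1)}$. Put $\pi^\pm:=\frac12(\pi_0\pm\pi_1)$.

\begin{lemma}\label{adjust}
Let $R$ be large in terms of $U$ and $\eps$. Then for $\psi\in T$, $|\sigma|\le H^2$ and $0\le i\le2U$,
$$|\hat\pi_i(\psi,\sigma)-\hat\pi^+(\psi,\sigma)-(-1)^i\hat\pi^-(\psi,\sigma)|\le\eps/U^2,\qquad|\hat\pi^-(1,\sigma)|\le\eps.$$
\end{lemma}

\begin{proof}
Let $w_1,w_2$ be the values of $y^{i\sigma}\hat\mu_y(\psi,\sigma)$ at $y=P^2$ and $y=P^4$. Up to $o(1)$ and a phase common to all $\pi_j$, we have $\hat\pi_j=w_1^{R'+2j}w_2^{R-j}$. Let $\iota>0$ be small in terms of $U$ and $\eps$. If $|w_1|$ or $|w_2|$ is at most $1-\iota$, all these products are at most $(1-\iota)^{R-2U}$, and we are done for large $R$.

Otherwise, for either $y$ and the corresponding $w$, the numbers $\psi(\fp)(p/y)^{-i\sigma}$ are within $O(\iota^{1/2})$ of $w$ in root mean square. Multiplying the values at $\fp$ and $\fp^*$, we find
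$$y^{2i\sigma}\hat\mu_y(\psi\psi^*,2\sigma)=w^2+O(\iota^{1/2}).$$
The character $\psi\psi^*$ has finite order. So \eqref{mu} forces $w^2=\mathsf m(2\sigma)+O(\iota^{1/2})$, whence $\sigma=O(\iota^{1/4})$ and $w^2=1+O(\iota^{1/4})$, with absolute constants. Thus $\hat\pi_{j+2}-\hat\pi_j=O(\iota^{1/4})$, which gives the first claim. If $\psi=1$, then \eqref{mu} gives $w_1,w_2=1+O(\iota^{1/4})$, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $R$ as in Lemma \ref{adjust}, and let $k_0:=\kappa+7+2R+2U$. Given $k\ge k_0$, put $R':=R+k-k_0$, and let $\ell$ be large in terms of $k$ and $\eps$. Let $V:\R\to[0,1]$ be smooth, equal to $1$ on $[-\ell,\ell]$ and supported on $[-\ell-1,\ell+1]$. With $\cZ$ the set of split primes up to $N^{1/U}$, define
$$\alpha(\fa):=\rho_\cZ(\fa)V\Bigl(\log\frac{aN^\delta P^{2R'+4R}}A\Bigr),\qquad\beta(\fa):=\rho_\cZ(\fa)V\Bigl(\log\frac{aN^\delta}A\Bigr).$$
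These are supported on norms $N^{1/2-\delta+o(1)}$, which are within the range of Lemma \ref{bessel}. For $1\le j\le U$ let $\alpha_j,\beta_j$ be their restrictions to ideals with exactly $j$ prime factors. Consider
$$\mathcal N:=\sum_{j,j'=1}^UB\bigl(\pi_{2U-j-j'}*\Gamma*\alpha_j,\ \Gamma*\beta_{j'}\bigr).$$
If $m$ contributes to $\mathcal N$, the number of prime factors of $N-m^2$ is
$$(\kappa+3)+(R+R'+2U-j-j')+4+j+j'=k.$$

By Lemma \ref{bessel}(i), applied for each $y$, every function $\alpha'$ with $|\alpha'|\le\alpha$ or $|\alpha'|\le\beta$ satisfies
\begin{equation}\label{size}
\|\alpha'\|_T^2\le(1+O(\eps))\,2\ell.
\end{equation}
The same lemma gives $\sum_{\psi\in T}|\hat\alpha'(\psi,\sigma)|^2\ll1$ for all $\sigma$. Since $\hat\Phi$ decays rapidly, for $T'\subset T$ and $\|\pi\|_1\ll1$ we have
\begin{equation}\label{mult}
\|\pi*\alpha'\|_{T'}\le\sup_{\psi\in T',\,|\sigma|\le H^2}|\hat\pi(\psi,\sigma)|\cdot\|\alpha'\|_T+O(1/H).
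\end{equation}
By the second part of Lemma \ref{gap}, the functions $\Gamma*\alpha'$ and $\pi_i*\Gamma*\alpha'$ are therefore tame.

Let $\lambda$ be the Liouville function. Use Lemma \ref{adjust}, \eqref{size}, \eqref{mult} and Proposition \ref{sharp} to replace $\pi_{2U-j-j'}$ by $\pi^++(-1)^{j+j'}\pi^-$. This gives
\begin{equation}\label{split}
\mathcal N=B(\pi^+*\Gamma*\alpha,\ \Gamma*\beta)+B(\pi^-*\Gamma*\lambda\alpha,\ \Gamma*\lambda\beta)+O(\eps\ell)\fM.
\end{equation}

We have $|\hat\pi^-\hat\Gamma|\le1-c_0$ for $\psi\in T$ and $|\sigma|\le H^2$. This follows from Lemma \ref{adjust} when $\psi=1$, and from Lemma \ref{gap} otherwise. By Proposition \ref{sharp}, the second term of \eqref{split} therefore has modulus at most
$$(1-c_0+O(\eps))\,2\ell\,\fM.$$

For the first term put $\rho_0(\fa):=\rho(\fa)V(\log(a/A))$, which is tame by Lemma \ref{bessel}(ii). The same lemma applies to $\alpha$ and $\beta$ for each $y$. Up to an error of norm $O(\eps\sqrt\ell)$, it shows that $\alpha_\psi$ and $\beta_\psi$ vanish for non-trivial $\psi$ and are translates of $V$ for trivial $\psi$. Convolution with $\pi^+*\Gamma$ or $\Gamma$ does not increase the error. It turns the translate into an average of functions $V(y-\log A-s)$ with $s=O(k)$, and such an average differs from $V(y-\log A)$ by $O(\sqrt k)$ in $L^2$, uniformly in $\ell$. As $\ell$ is large,
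$$\|\pi^+*\Gamma*\alpha-\rho_0\|_T+\|\Gamma*\beta-\rho_0\|_T=O(\eps\sqrt\ell).$$
By Proposition \ref{sharp}, the first term of \eqref{split} equals $B(\rho_0,\rho_0)+O(\eps\ell)\fM$.

The norms $a,b$ of the two arguments of $B$ always satisfy $|\log(ab/A^2)|\le\kappa+5$. Hence $B(\rho_0,\rho_0)\ge B(\rho,\rho_1)$, where $\rho_1$ is the restriction of $\rho$ to $|\log(a/A)|\le\ell-\kappa-5$. By Lemmas \ref{regular} and \ref{bessel}(ii), this is at least $(1-O(\eps))2\ell\fM$. Altogether
$$\mathcal N\ge(c_0-O(\eps))\,2\ell\,\fM.$$
Since $c_0$ depends only on $\delta$, we may take $\eps$ small enough that $\mathcal N\ge XL^{-1-o(1)}$.

Each $m$ contributes at most $L^{4+o(1)}$ to $\mathcal N$, so at least $XL^{-5-o(1)}$ values of $|m|$ contribute. For each of them, all prime factors of $N-m^2$ are split and lie in $(P_1,X/\sqrt Q]$. Only $O(X/P_1+X/\sqrt Q)$ values of $m$ make $N-m^2$ divisible by the square of such a prime. Discarding these leaves at least $X/L^6$ representations with distinct primes.
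\end{proof}

\end{document}
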